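\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
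\numberwithin{equation}{section}

\title{K-stability of cubic hypersurfaces via plane sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a direct proof that K-(semi/poly)stability and GIT (semi/poly)stability agree for cubic hypersurfaces of every dimension at least two, and that the two moduli stacks are isomorphic.
The main step bounds the expected vanishing order of a divisor over a GIT-semistable cubic by a determinant of jets at three points.
This determinant reduces to the plane cubic through the points, where it is estimated by linear algebra over $\C[[t]]$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main result}

A Fano hypersurface has two notions of stability.
One is the K-stability of Tian \cite{Tian} and Donaldson \cite{Donaldson}, which governs K\"ahler--Einstein metrics.
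The other is the GIT stability of its equation.
The first implies the second \cite{PT}, and the converse already fails for quartics.

For cubics the converse was proved in dimension two by Odaka--Spotti--Sun \cite{OSS}, in dimension three by Y.~Liu and C.~Xu \cite{LX}, in dimension four by Y.~Liu \cite{Liu}, and in dimension five by Kong--Shen--Zhao--Zhao \cite{KSZZ5}.
Pan--Wu \cite{PW} and Kong--Shen--Zhao--Zhao \cite{KSZZ} recently settled all remaining dimensions.
These proofs take an abstract K-semistable limit of smooth cubics and show that it is a cubic.
In this paper we work on the given cubic instead, and check the valuative criterion by an elementary computation that is the same in every dimension.

Let $U^{\mathrm{ss}}$ be the set of GIT-semistable points in the projective space of cubic forms in $n+2$ variables, and put $\mathcal{M}^{\mathrm{GIT}}_{\mathrm{cubic}}=[U^{\mathrm{ss}}/\PGL(n+2)]$.
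Write $\mathcal{M}^K$ for the moduli stack of K-semistable $\Q$-Fano $n$-folds of volume $3(n-1)^n$.
Its members that have a $\Q$-Gorenstein smoothing to a cubic form the substack $\mathcal{M}^K_{\mathrm{cubic}}$.
For $n\geq5$ the following is \cite[Theorem~1.1]{PW}.

\begin{theorem}\label{thm:main}
Let $n\geq2$.
A cubic hypersurface $X=V(f)\subset\PP^{n+1}$ is K-semistable, K-polystable or K-stable exactly when $f$ is GIT-semistable, GIT-polystable or GIT-stable, respectively.
The universal cubic induces an isomorphism $\mathcal{M}^{\mathrm{GIT}}_{\mathrm{cubic}}\cong\mathcal{M}^K_{\mathrm{cubic}}$.
\end{theorem}

\begin{proof}
We combine Theorem~\ref{thm:valuative} below with the general facts (1)--(5) of Theorem~\ref{thm:general}.
Each K-stability condition implies its GIT counterpart by (5).

Let $f$ be GIT-semistable.
By Theorem~\ref{thm:valuative}, $X$ is normal with positive log discrepancies, so it is $\Q$-Fano, and it is K-semistable by (1).
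If $f$ is GIT-stable, it has no limit under a nontrivial one-parameter subgroup of $\SL(n+2)$.
The inequality of Theorem~\ref{thm:valuative} is then always strict, and $X$ is K-stable.
In general, (2) and the equality case give:
\begin{equation}\label{eq:degenerations}
\parbox{0.8\textwidth}{every K-semistable special degeneration of $X$ is isomorphic to $V(f_0)$ for some $f_0$ in the closure of $\SL(n+2)\cdot f$.}
\end{equation}
If $f$ is GIT-polystable, this orbit is closed, so $X$ is K-polystable by (3).

The universal cubic now defines a morphism $\mathcal{M}^{\mathrm{GIT}}_{\mathrm{cubic}}\to\mathcal{M}^K$, which is an open immersion by Lemma~\ref{lem:deformations}.
Every cubic is smoothable, so it remains to show that any K-semistable limit $Z$ of smooth cubics over a pointed curve lies in the image.
After a finite base change, the same punctured family also has a GIT-semistable limit $X$ \cite[Lemma~5.3]{Mumford}.
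By (4), $Z$ and $X$ have a common K-semistable special degeneration, and by \eqref{eq:degenerations} it is a GIT-semistable cubic.
The image is open, so it contains $Z$.
\end{proof}

\begin{corollary}
Smooth cubic hypersurfaces of dimension $n\geq2$ are K-stable.
\end{corollary}

\begin{proof}
They are GIT-stable by \cite[Proposition~4.2]{MFK}.
\end{proof}

\subsection{Proof strategy}\label{subsec:strategy}

Put $H=\OO_X(1)$ and $R=\C[x_0,\dots,x_{n+1}]/(f)$, so that $-K_X\sim(n-1)H$.
The invariants in the next statement are recalled in Definition~\ref{def:invariants}.

\begin{theorem}\label{thm:valuative}
Let $X=V(f)$ be a GIT-semistable cubic of dimension $n\geq2$.
Then $X$ is normal, and every prime divisor $E$ over $X$ satisfies
\[
A_X(E)\geq(n-1)S_H(E).
\]
If equality holds, then $\gr_ER\cong\C[x_0,\dots,x_{n+1}]/(f_0)$, where $f_0$ is the limit of $f$ under a nontrivial one-parameter subgroup of $\SL(n+2)$.
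\end{theorem}

\begin{proof}
Normality is Corollary~\ref{cor:normal}.
Choose the coordinates $x_i$ to be a basis of $R_1$ adapted to $E$, and give $x_i$ the weight $w_i=\ord_E(x_i)$.
Let $f_0$ be the part of $f$ of lowest weight, and let $e$ be that weight.
Set
\begin{equation}\label{eq:numbers}
w=\sum_iw_i,\qquad \sigma=w-\frac{n+2}{3}\,e,\qquad a=A_X(E)-w+e.
\end{equation}
The Hilbert--Mumford criterion gives $\sigma\geq0$.
Propositions~\ref{prop:jets} and~\ref{prop:plane} provide an integer $\tau\geq0$ with
\[
(n+1)S_H(E)\leq w-\frac e3+a+\frac\tau2,
\qquad
\frac{n-1}{3}\,\tau\leq\sigma+a.
\]
Therefore
\[
(n+1)\bigl(A_X(E)-(n-1)S_H(E)\bigr)
\geq2(\sigma+a)-\frac{n-1}{2}\,\tau
\geq\frac{\sigma+a}{2}\geq0.
\]

Suppose that equality holds.
Then $\tau=\sigma+a=0$.
Lemma~\ref{lem:frame}(3) and Proposition~\ref{prop:plane} give $a\geq-\tau$, so $\sigma=a=0$.
The last assertion of Proposition~\ref{prop:jets} now identifies $\gr_ER$.
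Since $\sigma=0$, the form $f_0$ is the limit of $f$ under the one-parameter subgroup with weights $(n+2)w_i-w$.
This subgroup is nontrivial: some $w_i$ is zero because $H$ is globally generated, and $w>0$ because $S_H(E)>0$.
\end{proof}

The idea is easiest to see when all the $w_i$ vanish and three general points of the center of $E$ are smooth points of an integral plane section.
By B\'ezout's theorem, a nonzero form of degree $k$ on this curve cannot vanish to order greater than $k$ at all three points.
Expanding in the equations of the plane shows that the same holds on $X$.
Since $\dim R_k\sim3\binom{n+k}{n}$, the matrix of $k$-jets at the three points is injective and almost square.
Recomputing its determinant in coordinates adapted to $E$ gives $(n+1)S_H(E)\leq A_X(E)$, which is more than we need.

In general we rescale the coordinates by $t^{w_i}$ and replace the points by arcs transverse to $E$ (Sections~\ref{sec:frame} and~\ref{sec:jets}).
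Modulo $t$, the plane section may then become a triangle, or a conic and a line.
The integer $\tau$ measures the order to which this happens.
In both cases we find a lattice on which the rescaled equation vanishes modulo $t^\tau$, and GIT semistability bounds $\tau$ (Section~\ref{sec:plane}).
The gap between $n+1$ and $n-1$ absorbs the resulting error.

\subsection{Related earlier work}

The proofs in \cite{PW,KSZZ} follow the moduli continuity method of \cite{OSS,SS,LX,Liu}.
So does a third treatment of limits of cubics, by K.~Liu and H.~Xu \cite[Chapter~2]{KLHX}.
The method needs a K-stable member of the family, openness of K-stability, and properness of the K-moduli space.
Pan--Wu identify the limit using semistability of its tangent sheaf \cite{DGP}, adjunction theory, foliations, and normalized volumes of index-one covers.
The other two papers use varieties of minimal degree and a separate analysis of quadric images, again with normalized volumes.
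Another route is the ODP gap conjecture of \cite{SS}, for which a proof is proposed in \cite{ODP}.

None of these ingredients is used here.
The proof of Theorem~\ref{thm:valuative} needs only the Poincar\'e residue, B\'ezout's theorem, Weierstrass preparation, and the existence of an invariant not vanishing at $f$.
The general theory of K-stability enters only in the deduction of Theorem~\ref{thm:main} above.

Several of our devices have earlier sources.
Estimating $S_H(E)$ on a curve section through more than one point of the center is an idea of Abban--Zhuang \cite[Section~4]{AZ}, developed further by Hu \cite{Hu}.
Valuative and interpolation estimates for smooth hypersurfaces of higher degree appear in \cite{KLHX}.
Our determinant is a variant of the classical Wronskian, and it takes the place of inversion of adjunction.
Describing divisorial valuations by general arcs is standard \cite{ELM}.
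The lattice form of GIT semistability is close to that of Koll\'ar \cite{Kollar}.
The fact that a cubic contains the tangent spaces of its singular locus is familiar from work on slice rank; compare \cite{CM,KLP}.

\section{Preliminaries}

The ground field is $\C$, and $n\geq2$ throughout.

\subsection{K-stability and K-moduli}

\begin{definition}[Valuative invariants]\label{def:invariants}
Let $Z$ be a normal projective $\Q$-Gorenstein $n$-fold, $H$ an ample line bundle, and $R_k=H^0(Z,kH)$.
Let $E$ be a prime divisor on a resolution $\pi\colon Y\to Z$.
Its log discrepancy is $A_Z(E)=1+\ord_E(K_Y-\pi^*K_Z)$.
The subspaces $\mathcal{F}^\lambda R_k=\{s\mid\ord_E(s)\geq\lambda\}$ filter $R=\bigoplus_kR_k$, with associated graded ring $\gr_ER$.
A basis of $R_k$ is \emph{adapted} to $E$ if it contains a basis of each $\mathcal{F}^\lambda R_k$.
The orders along $E$ of the members of such a basis add up to
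$V_k=\sum_{\lambda\geq1}\dim\mathcal{F}^\lambda R_k$, and
\[
S_H(E)=\lim_{k\to\infty}\frac{V_k}{k\dim R_k}
=\frac1{H^n}\int_0^\infty\vol(\pi^*H-\lambda E)\,d\lambda>0.
\]
If $-K_Z\sim_\Q rH$ with $r>0$, put $\beta(E)=A_Z(E)-rS_H(E)$.
Such a variety is \emph{$\Q$-Fano} if all its log discrepancies are positive.
\end{definition}

A \emph{special degeneration} of a $\Q$-Fano variety is the central fiber of a special test configuration.

\begin{theorem}\label{thm:general}
Let $Z$ be a $\Q$-Fano variety, with $H$ and $R$ as above.
\begin{enumerate}
\item \textup{\cite{Fujita,Li}.}
If $\beta(E)\geq0$ for all $E$, then $Z$ is K-semistable.
If $\beta(E)>0$ for all $E$, then $Z$ is K-stable.
\item \textup{\cite{BHJ,Fujita}.}
A nontrivial special test configuration of $Z$ has central fiber $\Proj\gr_ER$ for some $E$, and its Futaki invariant is a positive multiple of $\beta(E)$.
In particular, $\beta(E)=0$ if the central fiber is K-semistable.
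\item \textup{\cite{LWX}.}
If $Z$ is K-semistable and is isomorphic to all of its K-semistable special degenerations, then $Z$ is K-polystable.
\item \textup{\cite[Theorem~1.1(1)]{BX}.}
Suppose that two $\Q$-Gorenstein families of $\Q$-Fano varieties over a smooth pointed curve are isomorphic away from the marked point.
If both central fibers are K-semistable, they have a common K-semistable special degeneration.
\item \textup{\cite{PT}; see also \cite[Theorem~3.4]{OSS}.}
A K-semistable, K-polystable or K-stable cubic hypersurface has the corresponding GIT property.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:deformations}
Near a fiber that is a cubic $n$-fold, a flat proper family is a family of cubic hypersurfaces, \'etale locally on the base.
Every isomorphism between families of $\Q$-Fano cubic $n$-folds is induced by a unique projective transformation.
\end{lemma}

\begin{proof}
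A cubic has $H^2(\OO_X)=H^1(\OO_X(1))=0$.
Hence $\OO_X(1)$ and its sections extend, and they embed the family near $X$.
A flat embedded deformation of a cubic hypersurface is again one.
The Picard scheme of a $\Q$-Fano variety is discrete, reduced and torsion-free.
So an $(n-1)$-st root of the relative anticanonical bundle is unique locally on the base.
Every isomorphism therefore preserves $\OO(1)$ locally on the base, and acts linearly on its sections.
\end{proof}

\subsection{Lattices and cubic forms}

Put $\oo=\C[[t]]$ and $\KK=\C((t))$, with $\ord t=1$.
The order of a vector is the least order of its entries, and a bar denotes reduction modulo $t$.
We identify a cubic form $f$ with the symmetric trilinear form satisfying $f(x,x,x)=f(x)$.

\begin{definition}[Lattices]
A \emph{lattice} $M$ is the $\oo$-span of a basis of $\KK^{n+2}$.
We write $\ind M$ for the order of the determinant of that basis.
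A sublattice $M'\subset M$ has \emph{index} $[M:M']=\ind M'-\ind M$.
The same definitions apply after adjoining $t^{1/2}$, still with $\ord t=1$.
\end{definition}

\begin{lemma}\label{lem:git}
Let $f$ be a GIT-semistable cubic form.
If $f(M,M,M)\equiv0\pmod{t^m}$ for a lattice $M$ over $\oo$ or $\oo[t^{1/2}]$, then $\frac{n+2}{3}\,m\leq\ind M$.
\end{lemma}

\begin{proof}
Take a homogeneous invariant $I$ of degree $d>0$ with $I(f)\neq0$, and a matrix $G$ whose columns are a basis of $M$.
Then $I(f\circ G)=(\det G)^{3d/(n+2)}I(f)$, and the left side has order at least $dm$.
\end{proof}

\begin{lemma}\label{lem:tangent}
Let $g$ be a cubic form on a finite free module $M$ over a $\Q$-algebra.
Let $\Phi\in M[[u_1,\dots,u_m]]$ satisfy $g(\Phi,\Phi,M)=0$.
Put $P=\Phi(0)$, and let $T$ be the span of $P$ and the vectors $\partial_i\Phi(0)$.
Then
\[
g(P,T,M)=0,\qquad g(T,T,T)=0.
\]
\end{lemma}

\begin{proof}
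Differentiating $g(\Phi,\Phi,x)=0$ once and twice gives
\[
g(\Phi,\partial_p\Phi,x)=0,\qquad
g(\partial_p\Phi,\partial_q\Phi,x)=-g(\Phi,\partial_p\partial_q\Phi,x).
\]
By linearity these identities hold for all $x\in M[[u]]$.
For $x=\partial_r\Phi$, the first shows that the right side of the second vanishes.
Now set $u=0$.
\end{proof}

\begin{corollary}\label{cor:normal}
A GIT-semistable cubic $V(f)$ is normal.
\end{corollary}

\begin{proof}
Let $P\neq0$ be a smooth point of a reduced irreducible component of $\{df=0\}\subset\C^{n+2}$.
Let $T$ be its tangent space, which contains $P$, and let $c$ be the codimension of $T$.
By Lemma~\ref{lem:tangent}, $f$ vanishes modulo $t$ on the lattice spanned by $t^{-1}P$, $T$ and $t\C^{n+2}$.
Lemma~\ref{lem:git} gives $c-1\geq(n+2)/3>1$.
So the hypersurface is regular in codimension one, and hence normal.
\end{proof}

\section{Coordinates adapted to a divisor}\label{sec:frame}

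In this section we use general arcs through a divisor to put the equation of the cubic in a convenient form.
From now on $X=V(f)$ is GIT-semistable and $E$ is a prime divisor over $X$.
We keep the notation $x_i,w_i,f_0,e,w,\sigma,a$ introduced with \eqref{eq:numbers}, and number the coordinates so that $w_0=0$.
Put
\[
M=\bigoplus_{i=0}^{n+1}t^{w_i}\oo\subset\KK^{n+2},\qquad g=t^{-e}f.
\]
In the coordinates $t^{-w_i}x_i$ of $M$, the form $g$ has coefficients in $\oo$ and reduction $f_0$.
Since $\ind M=w$, Lemma~\ref{lem:git} says that for every sublattice $M'\subset M$,
\begin{equation}\label{eq:git}
g(M',M',M')\equiv0\pmod{t^m}
\quad\Longrightarrow\quad
\frac{n+2}{3}\,m\leq\sigma+[M:M'].
\end{equation}

\begin{lemma}\label{lem:frame}
There are an integer $j\geq0$ and solutions $\Phi_0,\dots,\Phi_{n+1}\in M[[u_1,\dots,u_n]]$ of $g=0$ with the following properties.
Here $P_p=\Phi_p(0)$, and $p,q,r$ denote distinct indices.
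\begin{enumerate}
\item For every nonzero homogeneous $s\in R$, the series $s(\Phi_p)$ is divisible by $t^{\ord_E(s)}$.
Moreover, $g(\Phi_p,\Phi_p,M)\equiv0\pmod{t^j}$.
\item The vectors $P_p$ form a basis of $M$.
In the dual coordinates $y_p$,
\[
g=\sum_{p\neq q}b_{pq}\,y_p^2y_q+\sum_{p<q<r}c_{pqr}\,y_py_qy_r,
\]
where $\ord c_{pqr}=0$, $\ord b_{pq}=j$ and $\ord(b_{pq}b_{rq}-b_{pr}b_{qr})=2j$.
\item The vectors $P_p,\partial_1\Phi_p(0),\dots,\partial_n\Phi_p(0),P_q$ span a sublattice of $M$ of index $a+j$.
In particular, $a\geq-j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an open subset $Y$ of a resolution that meets $E$, maps into the chart $x_0=1$, and has \'etale coordinates $z_1,\dots,z_n$ with $E\cap Y=\{z_1=0\}$.
The Poincar\'e residue generates $\omega_X$ on this chart.
Its pullback is $\pm\rho\,dz_1\wedge\dots\wedge dz_n$, where
\begin{equation}\label{eq:residue}
\det\Bigl(x,\frac{\partial x}{\partial z_1},\dots,\frac{\partial x}{\partial z_n},N\Bigr)=3\rho\,f(x,x,N)
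\qquad\text{for every vector }N.
\end{equation}
After shrinking $Y$, the function $\rho$ is a unit times $z_1^{A_X(E)-1}$.

For $\xi=(\theta,\kappa)$ in the irreducible variety $\Omega=(E\cap Y)\times\C^*$, substitute
\[
z_1=\kappa t(1+u_1),\qquad z_i=z_i(\theta)+u_i\quad(i\geq2)
\]
in the Taylor expansion of $x=(x_0,\dots,x_{n+1})$ at $\theta$.
Call the result $\Phi_\xi$, and put $P_\xi=\Phi_\xi(0)$.
If $\ord_E(s)=\lambda$, then $s(\Phi_\xi)$ is divisible by $t^\lambda$.
The coefficient of $t^\lambda$ in $s(P_\xi)$ is $\kappa^\lambda(s/z_1^\lambda)(\theta)$, a nonzero regular function on $\Omega$.

Apply this first to the $x_i$.
We get $\Phi_\xi\in M[[u]]$.
Since the basis $x_i$ is adapted, the resulting functions on $\Omega$ are linearly independent, so the vectors $\overline P_\xi$ span $M/tM$.
Apply it next to the partial derivatives of $f$, and put
\[
j=\min_i\bigl(\ord_E(\partial f/\partial x_i)+w_i-e\bigr).
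\]
Then $g(\Phi_\xi,\Phi_\xi,M)\equiv0\pmod{t^j}$.
For general $\xi$ the linear form $g(P_\xi,P_\xi,\cdot)$ on $M$ has order exactly $j$, so $j\geq0$.
We take $\Phi_p=\Phi_{\xi_p}$ for a general point $(\xi_0,\dots,\xi_{n+1})$ of $\Omega^{n+2}$.
This gives (1).

Because the $\overline P_\xi$ span $M/tM$, the $P_p$ form a basis of $M$.
For the same reason, neither of the regular functions
\[
f_0(\overline P_\xi,\overline P_{\xi'},\overline P_{\xi''}),
\qquad
b(\xi,\xi')=\overline{t^{-j}g(P_\xi,P_\xi,P_{\xi'})}
\]
is identically zero.
This gives the orders of $c_{pqr}$ and $b_{pq}$.
The equation $g(P_\xi)=0$ shows that no cubes $y_p^3$ occur and that $b(\xi,\xi)=0$.
Hence $b(\xi,\xi')b(\xi'',\xi')-b(\xi,\xi'')b(\xi',\xi'')$ equals $-b(\xi',\xi'')^2$ when $\xi=\xi'$, so it is not identically zero either.
This proves (2).

Finally, substitute in \eqref{eq:residue} with $N=P_q$, and use $\partial/\partial u_1=\kappa t\,\partial/\partial z_1$.
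The determinant of the vectors in (3) has order $A_X(E)+e+j$.
Subtracting $\ind M=w$ gives $a+j$.
\end{proof}

\section{Jets and plane sections}\label{sec:jets}

In this section we bound $S_H(E)$ in terms of one plane cubic.
A \emph{coordinate plane} is the span of three of the vectors $P_p$.
Once a coordinate plane is chosen, we renumber so that these are $P_0,P_1,P_2$, and we read their indices modulo $3$.
Put
\[
\gamma=g(y_0,y_1,y_2,0,\dots,0),\qquad B=\oo[y_0,y_1,y_2]/(\gamma).
\]
Since $b_{p,p+2}\neq0$, the curve $\gamma=0$ over $\KK$ is smooth at $P_p$, with local parameter $\zeta=t^{-j}y_{p+1}/y_p$.
Expansion at the three points defines
\[
J_d\colon B_d\longrightarrow\bigl(\KK[\zeta]/(\zeta^{d+1})\bigr)^{3},
\qquad s\longmapsto(s/y_p^d)_{p=0,1,2}.
\]
Write $J_d$ as a matrix, using an $\oo$-basis of $B_d$ and the powers of $\zeta$.
Let $\Delta_d$ be the least order of a maximal minor.

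\begin{proposition}\label{prop:jets}
Suppose that a coordinate plane and an integer $\tau\geq j$ satisfy
\begin{equation}\label{eq:plane-bound}
\Delta_d\leq\frac32\,\tau\binom{d+2}{2}\qquad\text{for all }d\geq0.
\end{equation}
Then
\[
(n+1)S_H(E)\leq w-\frac e3+a+\frac\tau2.
\]
If moreover $\tau=a=0$, then $\gr_ER\cong\C[x]/(f_0)$.
\end{proposition}

\begin{proof}
We estimate the determinant of $k$-jets at $P_0,P_1,P_2$ in two systems of coordinates.

\emph{Step 1: the contribution of the weights.}
Let $\mathcal{G}^\lambda R\subset\mathcal{F}^\lambda R$ be the span of the monomials in $x$ of weight at least $\lambda$.
The associated graded ring of $\mathcal{G}$ is $\C[x]/(f_0)$.
Its total weight in degree $k$ is
\begin{align*}
W_k=\sum_{\lambda\geq1}\dim\mathcal{G}^\lambda R_k
&=w\binom{n+k+1}{n+2}-w\binom{n+k-2}{n+2}-e\binom{n+k-2}{n+1}\\
&=(3w-e)\frac{k^{n+1}}{(n+1)!}+O(k^n).
\end{align*}
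A monomial basis of $(\C[x]/(f_0))_k$ is also a basis of $R_k$.
By Nakayama's lemma, the same monomials in the $t^{-w_i}x_i$ form an $\oo$-basis of $\Lambda_k=(\oo[y]/(g))_k$.
Hence the matrix expressing any $\C$-basis of $R_k$ in any $\oo$-basis of $\Lambda_k$ has determinant of order $W_k$.

\emph{Step 2: jets in linear coordinates.}
Put $y'=(y_3,\dots,y_{n+1})$.
Consider the products $(y')^\mu s$, where $\mu\in\N^{n-1}$, $|\mu|\leq k$, and $s$ runs through ternary forms representing a basis of $B_{k-|\mu|}$.
They span $\Lambda_k$, because $\gamma$ lies in the ideal $(y')$ modulo $g$.
There are $\dim R_k$ of them, so they form a basis.

At $P_p$, for $p=0,1,2$, the functions $\zeta$ and $\eta=y'/y_p$ are local coordinates on $X_\KK$.
Divide each basis element by $y_p^k$ and expand it modulo $(\zeta,\eta)^{k+1}$.
This gives a matrix with $3\binom{n+k}{n}$ rows and $\dim R_k$ columns.
The expansion of $(y')^\mu s$ is divisible by $\eta^\mu$, and its coefficient of $\eta^\mu$ is $J_{k-|\mu|}(s)$.
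So the matrix is block triangular, with diagonal blocks $J_{k-|\mu|}$.

In each diagonal block, select the rows of a maximal minor of least order.
For each row not selected, append the corresponding unit column.
The number of new columns is $\delta_k=3\binom{n+k}{n}-\dim R_k=O(k^{n-1})$.
We obtain a square matrix $J$ with
\[
\ord\det J=\sum_{|\mu|\leq k}\Delta_{k-|\mu|}
\leq\frac32\,\tau\binom{n+k+1}{n+1}.
\]

\emph{Step 3: jets along $E$.}
The $k$-jet in $u$ of $s(\Phi_p)$ is obtained from the $k$-jet of $s/y_p^k$ by the linear map
\[
\Psi_p\colon\varphi(\zeta,\eta)\longmapsto
y_p(\Phi_p)^k\,\varphi\bigl(\zeta(\Phi_p),\eta(\Phi_p)\bigr).
\]
The series $y_p(\Phi_p)-1$, $\eta(\Phi_p)$ and $t^j\zeta(\Phi_p)$ have coefficients in $\oo$ and vanish at $u=0$.
Thus, in the monomial bases, the entries of $\Psi_p$ have order at least $-jk$.
By Lemma~\ref{lem:frame}(3) with $q=p+2$, the Jacobian determinant of $(\zeta,\eta)$ with respect to $u$ has order $a$ at $u=0$.
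The map $\Psi_p$ is block triangular by degree, and its diagonal blocks are the symmetric powers of the Jacobian matrix.
Therefore $\ord\det\Psi_p=a\binom{n+k}{n+1}$.

Now form $(\Psi_0\oplus\Psi_1\oplus\Psi_2)J$, and replace the basis of $\Lambda_k$ by a basis of $R_k$ adapted to $E$.
By Step~1, the replacement adds $W_k$ to the order of the determinant.
By Lemma~\ref{lem:frame}(1), the column of a basis element $s$ has order at least $\ord_E(s)$.
The other $\delta_k$ columns have order at least $-jk$.
Hence
\begin{equation}\label{eq:finite-level}
V_k-jk\delta_k\leq W_k+3a\binom{n+k}{n+1}+\frac32\,\tau\binom{n+k+1}{n+1}.
\end{equation}
Divide by $k\dim R_k\sim3k^{n+1}/n!$ and let $k\to\infty$ to get the first assertion.

If $\tau=a=0$, then $j=0$ and \eqref{eq:finite-level} reads $V_k\leq W_k$.
Since $\mathcal{G}^\lambda\subset\mathcal{F}^\lambda$ for all $\lambda$, the two filtrations coincide.
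\end{proof}

\section{The plane cubic}\label{sec:plane}

In this section we find a plane to which Proposition~\ref{prop:jets} applies.

\begin{proposition}\label{prop:plane}
There are a coordinate plane and an integer $\tau\geq j$ that satisfy \eqref{eq:plane-bound} and
\[
\frac{n-1}{3}\,\tau\leq\sigma+a.
\]
\end{proposition}

\begin{proof}
If $j>0$, take any coordinate plane and $\tau=j$, and use Lemmas~\ref{lem:triangle-jets} and~\ref{lem:triangle-git}.
If $j=0$, then $a\geq0$, and we use Lemmas~\ref{lem:splitting} and~\ref{lem:conic-jets}.
\end{proof}

\subsection{The triangle}

Assume that $j>0$.
Then $\overline\gamma$ is a nonzero multiple of $y_0y_1y_2$.

\begin{lemma}\label{lem:triangle-jets}
For every $d\geq0$ we have $\Delta_d=3j\lfloor d^2/4\rfloor\leq\frac32\,j\binom{d+2}{2}$.
\end{lemma}

\begin{proof}
The monomials $y_0^{d_0}y_1^{d_1}y_2^{d_2}$ of degree $d$ with $d_0d_1d_2=0$ form a basis of $B_d$.
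Near $P_0$, put $(y_0,y_1,y_2)=(1,t^j\zeta,t^j\zeta')$.
Then
\[
t^{-2j}\gamma\equiv c_{012}\,\zeta\zeta'+t^{-j}b_{01}\,\zeta+t^{-j}b_{02}\,\zeta'\pmod t,
\]
and the three coefficients are units.
So on the curve $\zeta'\in\zeta\,\oo[[\zeta]]$, and its reduction is a fractional linear function of $\zeta$ whose pole is neither $0$ nor $\infty$.
The monomial above has expansion $t^{j(d-d_0)}\zeta^{d_1}\zeta'^{\,d_2}$ at $P_0$, and similarly at $P_1$ and $P_2$.

Divide its column in $J_d$ by $t^{j(d-\max_pd_p)}$ and reduce modulo $t$.
At $P_0$, only the monomials with $d_0=\max_pd_p$ survive.
They give the $d$-jets of $1$, $\zeta^i$ and $\zeta'^{\,i}$ for $1\leq i\leq d/2$.
A nontrivial combination of these functions is a nonzero rational function of $\zeta$ with at most $d$ poles, so its $d$-jet at $0$ is nonzero.
Every monomial survives at one of the three points at least.
The reduced columns are therefore independent, and
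\[
\Delta_d=3j\sum_{i=0}^{d-1}\min(i,d-i)=3j\lfloor d^2/4\rfloor.\qedhere
\]
\end{proof}

To bound $j$, we apply \eqref{eq:git} to a lattice built from the tangent directions at two of the points.

\begin{lemma}\label{lem:triangle-git}
We have $\frac{n-1}{3}\,j\leq\sigma+a$.
\end{lemma}

\begin{proof}
For $p=0,1$, let $T_p\subset M$ be spanned by $P_p$, the vectors $\partial_i\Phi_p(0)$, and $t^jP_2$.
It has index $a+2j$ by Lemma~\ref{lem:frame}(3).
Lemma~\ref{lem:frame}(1) and Lemma~\ref{lem:tangent}, applied over $\oo/(t^j)$, give
\begin{equation}\label{eq:isotropic}
g(P_p,T_p,M)\equiv g(T_p,T_p,T_p)\equiv0\pmod{t^j}.
\end{equation}
Choose a basis $v_i$ of $T_0$ and integers $m_i$ such that the $t^{m_i}v_i$ form a basis of $T_1$.
Extend scalars to $\oo'=\oo[t^{1/2}]$, and let $T$ be spanned by the $t^{m_i/2}v_i$.
Then $T\subset T_0+T_1\subset M$ and $[M:T]=a+2j$.

The order of a multilinear form on basis vectors of $T$ is the mean of two orders.
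For the first, replace each argument by the matching basis vector of $T_0$ or of $T_1$; for the second, make the opposite choices.
So \eqref{eq:isotropic} gives the following bounds, for $p=0,1$.
\[
\begin{array}{l|l|c}
\text{values}&\text{compared with}&\text{order at least}\\ \hline
g(T,T,T)&g(T_0,T_0,T_0),\ g(T_1,T_1,T_1)&j\\
g(P_p,T,T)&g(P_p,T_0,T_1),\ g(P_p,T_1,T_0)&j\\
g(P_0,P_1,T)&g(P_0,P_1,T_0),\ g(P_0,P_1,T_1)&j\\
g(P_p,P_2,T)&g(P_p,P_2,T_0),\ g(P_p,P_2,T_1)&j/2
\end{array}
\]
We also have $g(P_p,P_p,M)\equiv0\pmod{t^j}$.
With the first three rows, this shows that $g$ vanishes modulo $t^j$ on
\[
M'=T+\oo'P_0+\oo'P_1.
\]
By the last row, the linear forms $g(P_1,P_2,\cdot)$ and $g(P_0,P_2,\cdot)$ induce a map $M'/T\to(\oo'/(t^{j/2}))^2$.
It sends $P_0,P_1$ to a basis, because $c_{012}$ is a unit.
Hence $[M':T]\geq j$, and $[M:M']\leq a+j$.
Now \eqref{eq:git} gives $\frac{n+2}{3}\,j\leq\sigma+a+j$.
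\end{proof}

\subsection{The remaining cases}

Assume that $j=0$.
On every coordinate plane, the curve $\overline\gamma=0$ is then smooth at the three vertices $\overline P_p$.
We say that a cubic form over $\oo$ \emph{splits modulo $t^m$} if it is congruent modulo $t^m$ to the product of a linear form and a quadratic form.

\begin{lemma}\label{lem:splitting}
\leavevmode
\begin{enumerate}
\item On every coordinate plane, the curve $\overline\gamma=0$ is either integral, or the union of an integral conic through the three vertices and a line through none of them.
\item There is a largest $\tau\geq0$ such that $g$ splits modulo $t^\tau$, and $\frac{n-1}{3}\,\tau\leq\sigma$.
\item On some coordinate plane, $\gamma$ does not split modulo $t^{\tau+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to show that the curve contains no line through a vertex, say $\overline P_0$.
Such a line would be the tangent line $\overline b_{01}y_1+\overline b_{02}y_2=0$.
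It meets $y_0=0$ at a point with $y_1y_2\neq0$, and this point lies on the curve only if $\overline b_{12}y_1+\overline b_{21}y_2=0$.
That is impossible, since $b_{01}b_{21}-b_{02}b_{12}$ is a unit.

(2) Suppose $g\equiv LQ\pmod{t^m}$ with $L$ linear and $m\geq1$.
Then $\overline L\neq0$, so $\{x\in M\mid L(x)\in t^m\oo\}$ has index $m$.
The form $g$ vanishes modulo $t^m$ on this sublattice, and \eqref{eq:git} gives $\frac{n-1}{3}\,m\leq\sigma$.
This inequality also holds for $m=0$.

(3) Suppose otherwise, and work modulo $t^{\tau+1}$.
On the plane with indices $p,q,r$, the linear factor has unit coefficients $l_p,l_q,l_r$ by (1).
As $g$ contains no cubes, the quadratic factor contains no squares.
Its coefficient of $y_py_q$ is therefore $b_{pq}/l_p=b_{qp}/l_q$.
So the ratio $l_p/l_q=b_{pq}/b_{qp}$ does not depend on the plane.
Comparing with the planes through $P_0$, we can scale all the linear factors to be restrictions of
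\[
L=y_0+\sum_{p\geq1}\frac{b_{p0}}{b_{0p}}\,y_p.
\]
The coefficients $b_{pq}/l_p$ are then independent of the plane as well, and they define a quadratic form $Q$.
A cubic monomial involves at most three variables, so $g\equiv LQ\pmod{t^{\tau+1}}$.
This contradicts the choice of $\tau$.
\end{proof}

\begin{lemma}\label{lem:conic-jets}
On the plane of Lemma~\ref{lem:splitting}(3), we have $\Delta_d\leq\tau\binom{d+2}{2}$ for all $d\geq0$.
\end{lemma}

\begin{proof}
The form $\gamma$ does not split over $\oo$, so it is irreducible over $\KK$ by Gauss's lemma.
The ring $B/tB$ is reduced, so each component of $\overline\gamma=0$ defines a valuation on $B$ for which $t$ has order one.
Let $C$ be the component containing the vertices.
We claim that
\begin{equation}\label{eq:gauss}
\ord J_d(s)=\ord_C(s)\qquad\text{for }0\neq s\in B_d.
\end{equation}
The completed local ring of $\Proj B$ at the vertex $\overline P_p$ is $\oo[[\zeta]]$.
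In it, $s/y_p^d=t^{\ord_C(s)}\varphi_p$ with $\overline\varphi_p\neq0$.
By Weierstrass preparation, $s$ has $\ord_\zeta\overline\varphi_p$ zeros on the geometric generic fiber that specialize to $\overline P_p$, counted with multiplicity.
It has $3d$ zeros in all, so $\ord_\zeta\overline\varphi_p\leq d$ for some $p$.
This proves \eqref{eq:gauss}.

By the Smith normal form of $J_d$, there is thus a basis $s_i$ of $B_d$ with
\[
\Delta_d=\sum_i\ord_C(s_i).
\]
If $\tau=0$, then $C$ is the whole special fiber, and $\Delta_d=0$.

Suppose that $\tau>0$.
Write $\gamma=LQ-t^\tau h$, where $\overline Q$ defines the conic $C$ and $\overline L$ defines a line $\Gamma$.
If $h\equiv LQ'+L'Q\pmod t$, then $\gamma\equiv(L-t^\tau L')(Q-t^\tau Q')\pmod{t^{\tau+1}}$, which is excluded.
So $\overline Q|_\Gamma$ does not divide $\overline h|_\Gamma$.
Choose a point $\nu\in\Gamma$ at which $\overline Q|_\Gamma$ vanishes to higher order than $\overline h|_\Gamma$.

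Let $s\in B_d$ satisfy $\ord_C(s)\geq m\tau$ for an integer $m\geq0$.
The relation $LQ=t^\tau h$ in $B$ gives $\ord_\Gamma(L)\geq\tau$.
Hence $sL^m$ has order at least $m\tau$ along both components, so $sL^m=t^{m\tau}s'$ with $s'\in B$.
Multiplying by $Q^m$ and cancelling $t^{m\tau}$, we get
\[
sh^m=s'Q^m.
\]
It follows that $\overline s|_\Gamma$ vanishes to order at least $m$ at $\nu$.

The $s_i$ with $\ord_C(s_i)>m\tau$ have independent reductions that vanish on $C$.
Their restrictions to $\Gamma$ are therefore independent binary forms of degree $d$, each vanishing to order at least $m$ at $\nu$.
So there are at most $d+1-m$ of them if $m\leq d$, and none if $m>d$.
Summing over $m\geq0$ gives
\[
\Delta_d\leq\tau\sum_{m=0}^{d}(d+1-m)=\tau\binom{d+2}{2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{KSZZ26b}

\bibitem[AZ22]{AZ}
H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.

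\bibitem[BHJ17]{BHJ}
S.~Boucksom, T.~Hisamoto, and M.~Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017), 743--841.

\bibitem[BX19]{BX}
H.~Blum and C.~Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019), 609--656.

\bibitem[CM22]{CM}
A.~Cohen and G.~Moshkovitz, \emph{Structure vs.\ randomness for bilinear maps}, Discrete Anal. (2022).

\bibitem[DGP20]{DGP}
S.~Druel, H.~Guenancia, and M.~P\u{a}un, \emph{A decomposition theorem for $\Q$-Fano K\"ahler--Einstein varieties}, arXiv:2008.05352.

\bibitem[Don02]{Donaldson}
S.~K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. \textbf{62} (2002), 289--349.

\bibitem[ELM04]{ELM}
L.~Ein, R.~Lazarsfeld, and M.~Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. \textbf{140} (2004), 1229--1244.

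\bibitem[Fuj19]{Fujita}
K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019), 309--338.

\bibitem[Hu26]{Hu}
Y.~Hu, \emph{K-stability of a class of smooth Fano complete intersections}, arXiv:2610.03311.

\bibitem[KLP21]{KLP}
D.~Kazhdan, A.~Lampert, and A.~Polishchuk, \emph{Schmidt rank and singularities}, arXiv:2104.10198.

\bibitem[Kol97]{Kollar}
J.~Koll\'ar, \emph{Polynomials with integral coefficients, equivalent to a given polynomial}, Electron. Res. Announc. Amer. Math. Soc. \textbf{3} (1997), 17--27.

\bibitem[KSZZ26a]{KSZZ5}
Kong, Shen, Zhao, and Zhao, preprint on cubic fivefolds, as described in \cite{PW}.

\bibitem[KSZZ26b]{KSZZ}
Kong, Shen, Zhao, and Zhao, preprint on cubic hypersurfaces of arbitrary dimension (2026), as described in \cite{PW,KLHX}.

\bibitem[Li17]{Li}
C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017), 3147--3218.

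\bibitem[Liu22]{Liu}
Y.~Liu, \emph{K-stability of cubic fourfolds}, J. Reine Angew. Math. \textbf{786} (2022), 55--77.

\bibitem[LWX21]{LWX}
C.~Li, X.~Wang, and C.~Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. \textbf{34} (2021), 1175--1214.

\bibitem[LX19]{LX}
Y.~Liu and C.~Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. \textbf{168} (2019), 2029--2073.

\bibitem[LX26]{KLHX}
K.~Liu and H.~Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem[MFK94]{MFK}
D.~Mumford, J.~Fogarty, and F.~Kirwan, \emph{Geometric invariant theory}, third ed., Springer, 1994.

\bibitem[Mum77]{Mumford}
D.~Mumford, \emph{Stability of projective varieties}, Enseign. Math. \textbf{23} (1977), 39--110.

\bibitem[Ope26]{ODP}
OpenAI, \emph{The ordinary-double-point gap in every dimension}, preprint (2026), \texttt{github.com/openai/math}.

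\bibitem[OSS16]{OSS}
Y.~Odaka, C.~Spotti, and S.~Sun, \emph{Compact moduli spaces of del Pezzo surfaces and K\"ahler--Einstein metrics}, J. Differential Geom. \textbf{102} (2016), 127--172.

\bibitem[PT09]{PT}
S.~T. Paul and G.~Tian, \emph{CM stability and the generalized Futaki invariant I}, arXiv:math/0605278; \emph{II}, Ast\'erisque \textbf{328} (2009), 339--354.

\bibitem[PW26]{PW}
L.~Pan and H.~Wu, \emph{K-stability and GIT for cubic hypersurfaces}, arXiv preprint, November 2026.

\bibitem[SS17]{SS}
C.~Spotti and S.~Sun, \emph{Explicit Gromov--Hausdorff compactifications of moduli spaces of K\"ahler--Einstein Fano manifolds}, Pure Appl. Math. Q. \textbf{13} (2017), 477--515.

\bibitem[Tia97]{Tian}
G.~Tian, \emph{K\"ahler--Einstein metrics with positive scalar curvature}, Invent. Math. \textbf{130} (1997), 1--37.

\end{thebibliography}

\end{document}
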